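\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\chat}{\widehat{\C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RF}{\operatorname{RF}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf Smooth curves under a rational map\\ with a Sierpi\'nski Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

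\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a hyperbolic rational map whose Julia set is a Sierpi\'nski curve.
We prove that the forward orbit of a real analytic arc crossing the Julia set
is either contained in a real algebraic curve or dense in the sphere.
For almost every such $f$, every $C^1$ arc crossing the Julia set has a dense orbit.
The underlying result concerns geodesic planes in the Lyubich--Minsky lamination of $f$,
and is a counterpart for rational maps of the theorems of Ratner, Shah and
McMullen--Mohammadi--Oh.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper carries the rigidity of geodesic planes across Sullivan's dictionary,
from Kleinian groups to rational maps.

\head{Sierpi\'nski Julia sets.}
Throughout, $f:\chat\to\chat$ is a rational map of degree $d\ge 2$ with two properties:
\begin{quote}
$f$ is {\em hyperbolic}: every critical orbit tends to an attracting cycle; and

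its Julia set $J$ is a {\em Sierpi\'nski curve}: the Fatou components are Jordan domains with
disjoint closures, their union is dense, and their diameters tend to zero.
\end{quote}
Such maps form an open subset of the space $\Rat_d$ of all maps of degree $d$.
They play the role of convex cocompact acylindrical Kleinian groups.
For examples see \cite{Milnor}, \cite{DLU}.

\head{Crossing arcs.}
By an {\em arc} we mean a $C^1$ embedding $\gamma$ of a compact interval in $\chat$,
with nowhere vanishing derivative. Its {\em orbit} is $\bigcup_{n\ge 0}f^n(\gamma)$.

A connected set is {\em peripheral} if it is a point or lies in the closure of one Fatou component.
Otherwise it {\em crosses} $J$. The orbit of a peripheral arc stays in the closures of finitely
many Fatou components. For all other arcs we prove:

\begin{theorem}\label{thm:main}
The orbit of a real analytic arc crossing $J$ is either contained in a real algebraic curve
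or dense in $\chat$.
\end{theorem}

One curve accounts for all the exceptions, and one derivative is enough to detect it.

\begin{theorem}\label{thm:C1}
There is a real algebraic curve $\Sigma\subset\chat$, possibly empty, with $f(\Sigma)\subset\Sigma$,
such that for every arc $\gamma$ crossing $J$, either
\begin{enumerate}
\item the tangent lines to the curves $f^n(\gamma)$ are dense in the projectivized tangent bundle of $\chat$; or
\item $f^n(\gamma)\cap\Sigma$ is uncountable for some $n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:generic}
The curve $\Sigma$ is empty unless an iterate of $f$ has a repelling fixed point with real multiplier.
In particular, for almost every $f$ as above, every arc crossing $J$ has a dense orbit.
\end{theorem}

\head{Remarks.}
\begin{enumerate}
\item Both cases of Theorem \ref{thm:main} occur. The map $z^2-1/(16z^2)$ satisfies our
hypotheses \cite{DLU}, and the real axis is invariant and crosses $J$.
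\item Some smoothness is needed. When $f$ is critically finite, an iterate of $f$ preserves a
Jordan curve through the postcritical set \cite{GHMZ}, and such a curve crosses $J$.
\item In Theorem \ref{thm:C1}(2) one cannot require $f^n(\gamma)\subset\Sigma$,
since an arc of $\Sigma$ can be perturbed inside a Fatou component.
\end{enumerate}

\head{Comparison with earlier work.}
Ratner \cite{Ratner} and Shah \cite{Shah} proved that a geodesic plane in a compact hyperbolic
3-manifold is closed or dense. McMullen, Mohammadi and Oh obtained the same dichotomy
in the interior of the convex core of an acylindrical manifold \cite{MMO1}, \cite{MMO2};
see \cite{BO} for manifolds with cusps and \cite{LO} for higher dimensions.
Smooth arcs under toral automorphisms were studied by Franks \cite{Franks} and Ma\~n\'e \cite{Mane}.
All of these take place on homogeneous spaces.

For a rational map, the role of the 3-manifold is played by the lamination of
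Lyubich and Minsky \cite{LM}. Glutsyuk \cite{Glutsyuk} proved density theorems for its horospheres.
The problem of finding the {\em invariant} analytic curves of a rational map goes back to Fatou.
Eremenko \cite{Eremenko} showed, under hypotheses on the critical and periodic points it contains,
that an invariant analytic Jordan curve on which the map is not injective is algebraic unless the map
is a Latt\`es example. As far as we know, no classification of the orbit closures of planes,
or of arcs that are not invariant, was available except for quotients of affine maps.

\head{The case of a Jordan curve.}
Theorem \ref{thm:main} does not hold for all hyperbolic maps.
Under $z\mapsto z^2$, a radial segment through the unit circle accumulates on the cone over a
closed set invariant under angle doubling. This cone can have fractional dimension.

\head{Planes in the lamination.}
Our results come from a statement about a group action.
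A {\em frame} is a meromorphic function $\phi:\C\to\chat$ that linearizes $f$ along a backward
orbit in $J$, with any choice of affine coordinate on $\C$ (\S\ref{sec:frames}).
Identifying $\phi$ with $f\circ\phi$, we obtain the frame bundle $X$ of the quotient lamination of \cite{LM}.
The affine group acts on $X$ on the right, by $[\phi]\alpha=[\phi\circ\alpha]$.
Table 1 collects the notation.

\begin{table}[htbp]
\[
\begin{array}{rcl}
\Aff &=& \{w\mapsto aw+b : a\in\C^*,\ b\in\C\}\\
A &=& \{a_t:w\mapsto e^tw\ :\ t\in\R\}\\
N &=& \{n_b:w\mapsto w+b\ :\ b\in\C\}\\
U &=& \{u_s=n_s : s\in\R\}\\
V &=& \{v_s=n_{is} : s\in\R\}\\
X &=& \{\text{frames}\}/\langle f\rangle\\
K(x) &=& \phi^{-1}(J)\subset\C,\ \text{ where } x=[\phi]\\
\RF &=& \{x\in X: 0\in K(x)\}\\
X^* &=& \{[\phi]\in X:\phi(\R)\text{ crosses }J\}
\end{array}
\]
\caption{Groups and spaces attached to $f$.}
\end{table}

An orbit $xAU$ is a line in a leaf. Equivalently, it is a geodesic plane through the marked point at
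infinity of a hyperbolic leaf. We call $x$ a {\em mirror} if $K(x)$ is invariant under
$w\mapsto\overline w$. The mirrors form a proper, closed, $AU$-invariant subset of $X$.

\begin{theorem}\label{thm:planes}
For every $x\in X^*$, either $x$ is a mirror or $xAU$ is dense in $X$.
\end{theorem}

\head{Discussion of the proofs.}
The central idea comes from \cite{MMO2}. A slice of a Sierpi\'nski curve with well separated holes
contains a Cantor set that is thick at every scale. Such Cantor sets define a compact set
to which horocycles return often enough for Margulis's method of minimal sets \cite{Margulis} to apply.
In \S\ref{sec:rec} we build such a set $W\subset X^*$.

The method also needs nearby horocycles to diverge like polynomials of bounded degree.
No Lie group guarantees this here. Two leaves through one point differ by a holomorphic
map $H$, which ranges over a compact family that need not be finite dimensional (\S\ref{sec:frames}).
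The divergence is measured by $\Im H$ on the real axis, and we lose control of its degree
when $H$ approaches a map that is real on $\R$.

In \S\ref{sec:alg} we show that this degeneration is rigid.
If $H$ is real, the line is algebraic, and on large scales it looks like a mirror.
In \S\ref{sec:sweep} we show that a strip of parallel lines meeting the Julia set has a dense orbit.
We produce such a strip in \S\ref{sec:far} when there is no mirror nearby, and in
\S\ref{sec:near} when there is one.

\head{Question.}
Does Theorem \ref{thm:main} hold when $J=\chat$ and $f$ is critically finite but not a Latt\`es example?
Our argument uses the absence of critical points in $J$, and does not cover this case.

\section{The frame bundle of a rational map}\label{sec:frames}

In this section we construct $X$, and describe how two leaves through the same point
separate (Theorem \ref{thm:split}).

We take $\infty$ to be an attracting periodic point, so $J\subset\C$. We write $D(r)=B(0,r)$.
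Convergence of functions is locally uniform. Closed subsets of $\C$ converge in the local Hausdorff
topology. By Hurwitz's theorem, if $F_k$ converges to a nonconstant meromorphic function $F$, then
$F_k^{-1}(J)\to F^{-1}(J)$.

The following facts are standard \cite{Milnor:book}. We have $|(f^n)'|\ge c\lambda^n$ on $J$,
with $c>0$ and $\lambda>1$. There is an $r_0>0$ such that, for $z\in J$, all branches of $f^{-n}$ on $B(z,4r_0)$
are univalent and finite. There is an $m$ with $f^m(B(z,r_0))\supset J$ for all $z\in J$.
Finally, $J$ is connected and locally connected, and each nonempty relatively open subset of $J$
contains a Jordan curve.

\head{Frames.}
We recall the construction of \cite{LM}.
Let $\omega=(z_0,z_1,\dots)$ be a backward orbit in $J$, so $f(z_{n+1})=z_n$.
Let $g_n$ be the branch of $f^{-n}$ sending $z_0$ to $z_n$.
By the Koebe theorem, $g_n(B(z_0,2r_0))$ has diameter $O(\lambda^{-n})$.
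Thus the distortion of $f$ along these sets is summable, and
\[
\psi_\omega=\lim_{n\to\infty}\,(g_n-z_n)/g_n'(z_0)
\]
exists and is univalent on $B(z_0,2r_0)$, the convergence being uniform in $\omega$.
Its inverse $\phi_\omega$ is univalent on $D(\rho_0)$, $\rho_0=r_0/2$, and satisfies
\begin{equation}\label{eq:fun}
f(\phi_\omega(w))=\phi_{f\omega}(f'(z_0)w),\qquad f\omega=(f(z_0),z_0,z_1,\dots).
\end{equation}
This equation extends $\phi_\omega$ to a meromorphic function on $\C$, depending continuously on $\omega$.

A {\em frame} is a function $\phi=\phi_\omega\circ\alpha$ with $\alpha\in\Aff$.
Let $\cF$ be the space of frames, and put $K(\phi)=\phi^{-1}(J)$.
Equation (\ref{eq:fun}) provides frames $\phi^{(n)}$, the {\em lifts} of $\phi$, with
$\phi^{(0)}=\phi$ and $f\circ\phi^{(n+1)}=\phi^{(n)}$. For the moment they depend on $(\omega,\alpha)$.
On any given disk, $\phi^{(n)}$ is univalent and finite for all large $n$.

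\begin{lemma}\label{lem:base}
If $\phi(0)\in J$, then $c=\phi'(0)\ne0$ and $\phi(w)=\phi_\omega(cw)$, where
$\omega=(\phi^{(n)}(0))_{n\ge0}$. In particular $\phi$ is univalent on $D(\rho_0/|c|)$.
\end{lemma}

\head{Proof.}
Write $\phi=\phi_\eta\circ\alpha$, and let $\eta_n,\omega_n$ be the orbits with their first $n$ terms removed.
For $n$ large, $\eta_n$ and $\omega_n$ start close together and follow the same inverse branches.
Then $\psi_{\eta_n}$ and $\psi_{\omega_n}$ are limits of affine normalizations of the same maps,
so they differ by an affine map. Thus $\phi^{(n)}$ is the composition of $\phi_{\omega_n}$ with a linear map.
Now apply $f^n$.
\qed

Let $\Lambda=\max_J|f'|$. By the lemma, the frames with $\phi(0)\in J$ and $1\le|\phi'(0)|\le\Lambda$
form a compact set $\cF_0$. By expansion, if $\phi(0)\in J$ then
some iterate $f^n\circ\phi$ or some lift $\phi^{(n)}$ lies in $\cF_0$.

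\begin{lemma}\label{lem:K}
The set $K(\phi)$ is connected and unbounded. It is not invariant under any nonzero translation.
\end{lemma}

\head{Proof.}
We may assume $0\in K=K(\phi)$. Put $R_n=1/|(\phi^{(n)})'(0)|$, so $R_n\to\infty$.
The map $\phi^{(n)}$ is univalent on $D(\rho_0R_n)$, and its image there contains a disk of fixed size
centered on $J$. Hence $K$ is unbounded.
For $w\in K$, the points $\phi^{(n)}(0)$ and $\phi^{(n)}(w)$ are close when $n$ is large.
They are joined by a small continuum in $J$, which pulls back to one in $K$. So $K$ is connected.

Suppose $K+b=K$ with $b\neq0$. Let $\Psi$ be a limit of the frames $\phi^{(n)}(R_nw)$.
Then $K(\Psi)$ is invariant under $\R b$. It is connected and nowhere dense, so it is a single line.
This is impossible, since $J$ is nowhere locally an arc.
\qed

\head{Blowing up.}
Let $\alpha_k(w)=z_k+b_kw$, with $b_k\to0$ and $\dist(z_k,J)=O(|b_k|)$.
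Choose $z_k'\in J$ nearest to $z_k$, and a backward orbit $\omega_k$ starting at $z'_k$.
The frames $\phi_k=\phi_{\omega_k}(\alpha_k-z_k')$ satisfy
\begin{equation}\label{eq:blow}
\phi_k(w)=\alpha_k(w+o(1)).
\end{equation}
By compactness of $\cF_0$, there are $n_k\to\infty$ such that, along a subsequence,
$f^{n_k}\circ\phi_k$ converges to a frame. Then $f^{n_k}\circ\alpha_k$ has the same limit.

The next lemma is a special case of a theorem of Levin \cite{Levin}.

\begin{lemma}\label{lem:levin}
Let $B$ be a disk centered on $J$. Let $\tau_k:B\to\C$ be holomorphic, with
$\tau_k^{-1}(J)=J\cap B$ and $\tau_k\to\id$. Then $\tau_k=\id$ for all large $k$.
\end{lemma}

\head{Proof.}
Otherwise, since $J$ is perfect, along a subsequence we can find $z_k\in J$ tending to the center of $B$
with $b_k=\tau_k(z_k)-z_k\ne0$. Blow up along $\alpha_k(w)=z_k+b_kw$ to obtain a frame $\phi$.
Since $\alpha_k^{-1}\tau_k\alpha_k(w)\to w+1$, we get $K(\phi)+1=K(\phi)$, contrary to Lemma \ref{lem:K}.
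\qed

\begin{prop}\label{prop:unique}
If $\phi_\omega=\phi_\eta$, then $\omega=\eta$.
\end{prop}

\head{Proof.}
Let $\phi^{(n)}$ and $\chi^{(n)}$ be the lifts given by $\omega$ and $\eta$.
Choose $R_k\to\infty$ and $n_k,m_k\to\infty$ such that the frames
\[
\Psi_k(w)=\phi^{(n_k)}(R_kw),\qquad \tilde\Psi_k(w)=\chi^{(m_k)}(R_kw)
\]
converge in $\cF_0$. They satisfy $f^{n_k}\circ\Psi_k=f^{m_k}\circ\tilde\Psi_k$.
The maps $\tau_k=\tilde\Psi_k\circ\Psi_k^{-1}$ are defined on a fixed disk centered on $J$.
They preserve $J$, and converge to a univalent map $\tau$.
By Lemma \ref{lem:levin}, $\tau_k=\tau$ for $k\ge j$, say.

Thus $f^{m_k}\circ\tau=f^{n_k}$ for all $k\ge j$.
Comparing the equations for $j$ and for large $k$, we find that $m_k-m_j=n_k-n_j$; call this number $l_k$.
Applying $f^{m_j}$ to $\tilde\Psi_k=\tau\circ\Psi_k$ gives $\chi^{(l_k)}=\phi^{(l_k)}$.
Since $l_k\to\infty$, we have $\omega=\eta$.
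\qed

\head{The space $X$.}
It follows that $(\omega,c)\mapsto\phi_\omega(cw)$ is a homeomorphism onto the set of frames with $\phi(0)\in J$.
Any convergent sequence in $\cF$ can be moved into this set by a convergent sequence of translations,
by Hurwitz's theorem. Hence $\cF$ is locally compact, the lifts of a frame are unique, and
$\phi\mapsto f\circ\phi$ is a homeomorphism of $\cF$.
The resulting action of $\mathbb Z$ is free. It is proper, because derivatives at points of $K(\phi)$
tend to $\infty$ under iteration and to $0$ under lifting.

So $X=\cF/\langle f\rangle$ is locally compact and metrizable, $\Aff$ acts on it continuously,
and $\RF$ is compact and $A$-invariant.
A representative of $x\in X$ is {\em good} if it is univalent and finite on $D(10)$. Every $x$ has one.

For affine maps $\alpha_k$ with $\alpha_k'\to0$, we write $\alpha_k\to x$ if
$f^{n_k}\circ\alpha_k$ converges to a representative of $x$ for some $n_k\ge0$.
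This forces $\dist(\alpha_k(0),J)=O(|\alpha_k'|)$, and it is equivalent to $[\phi_k]\to x$ for any
frames $\phi_k$ satisfying (\ref{eq:blow}). In particular, any representative of $x$ can be used as the limit.

\begin{prop}\label{prop:X}
Every orbit of $\Aff$ is dense in $X$. There is an $\epsilon_0>0$ such that if $x\in\RF$,
$x\alpha=x$ and $|\alpha'-1|<\epsilon_0$, then $\alpha=\id$.
\end{prop}

\head{Proof.}
Let $\phi$ be a frame and let $\omega=(z_n)$ be a backward orbit in $J$.
The image of $\phi^{(n+m)}$ contains a disk of radius $r_0$ centered on $J$, so the image of $\phi^{(n)}$ contains $J$.
Choose $w$ with $\phi^{(n)}(w)=z_n$. By Lemma \ref{lem:base}, $\phi\circ\Aff$ contains a frame
$\phi_\eta$ such that $\eta$ agrees with $\omega$ for $n$ steps. This proves density.

Conjugating $\alpha$ by $a_t$, $t\gg0$, makes its translation part small.
So if the second assertion fails, there are $\phi_k\in\cF_0$ and $\alpha_k\to\id$, $\alpha_k\neq\id$, with
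$[\phi_k\circ\alpha_k]=[\phi_k]$. The action of $f$ is free and proper, so
$\phi_k\circ\alpha_k=\phi_k$ for large $k$. This contradicts the univalence of $\phi_k$ on a fixed disk.
\qed

\head{Separation of leaves.}
Two frames are {\em tangent} if they have the same value, lying in $J$, and the same derivative at $0$.
Let $\cP$ be the set of tangent pairs $(\Psi,\tilde\Psi)$ with $|\Psi'(0)|=1$ and
$\Psi^{(1)}(0)\ne\tilde\Psi^{(1)}(0)$. It is compact, since $f$ is locally injective near $J$.
For some fixed $\rho\in(0,\rho_0/2)$, each pair in $\cP$ has a univalent {\em transition map} $H$ on $D(\rho)$, with
\[
\Psi=\tilde\Psi\circ H,\qquad H(0)=0,\qquad H'(0)=1.
\]
By Proposition \ref{prop:unique}, $H\neq\id$. So the transition maps form a compact family
containing no affine map.

\begin{theorem}\label{thm:split}
Let $\phi\ne\chi$ be tangent frames. Let $n$ be the largest integer with $\phi^{(n)}(0)=\chi^{(n)}(0)$,
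and put $R=1/|(\phi^{(n)})'(0)|$. Then $(\phi^{(n)}(Rw),\chi^{(n)}(Rw))$ belongs to $\cP$.
If $H$ is its transition map, then
\[
\phi^{(n)}(w)=\chi^{(n)}(R\,H(w/R))\qquad\text{on }D(\rho R).
\]
If $\phi$ is fixed and $\chi\to\phi$, then $R\to\infty$.
\end{theorem}

\head{Proof.}
By Lemma \ref{lem:base} the two backward orbits differ, so $n$ exists.
The lifts $\phi^{(n)}$ and $\chi^{(n)}$ are tangent by the chain rule. This gives the first two assertions.
If $\chi\to\phi$, then the backward orbit of $\chi$ converges to that of $\phi$.
Both start at the same point, so they agree for more and more steps.
\qed

\section{Cantor sets and recurrence}\label{sec:rec}

In this section we construct a compact set on which the horocycle flow $U$ is recurrent at all scales.

Call $x=[\phi]$ a {\em window} if $\phi([-1,1])$ crosses $J$.
The {\em tangent maps} of an arc $\gamma:I\to\C$ are
\[
\tau_{t,r}(w)=\gamma(t)+r\gamma'(t)w,\qquad t\in I,\ r>0.
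\]
Let $E(\gamma)\subset X$ be the set of limits of sequences $\tau_{t_k,r_k}$ with
$r_k\to0$ and $\dist(t_k,\partial I)/r_k\to\infty$.
It is $A$-invariant, and it is closed by a diagonal argument.
It is $U$-invariant because $\tau_{t_k+r_ks,r_k}(w)=\tau_{t_k,r_k}(s+w+o(1))$.

\begin{theorem}\label{thm:W}
There are a compact $A$-invariant set $W\subset\RF\cap X^*$ and a constant $\theta\in(0,1)$ with these properties.
\begin{enumerate}
\item For $y\in W$ and $r>0$, the set $T(y)=\{s\in\R:yu_s\in W\}$ contains a point with $\theta^2r\le|s|\le r$.
\item For each window $x$ there is a Cantor set $T_x\subset K(x)\cap[-1,1]$ such that
every limit of a sequence $xu_{s_k}a_{t_k}$, with $s_k\in T_x$ and $t_k\to-\infty$, lies in $W$.
\item If $\gamma$ crosses $J$, then $E(\gamma)$ meets $W$.
\end{enumerate}
\end{theorem}

The set $W$ is modeled on the set $\RF_kM$ of \cite[\S4]{MMO2}.
Unlike that set, it is arranged to be a compact subset of the open set $X^*$.

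\head{Peripheral sets.}
The preimage under $f$ of a closed Fatou disk is a finite disjoint union of closed Fatou disks.
So a connected set is peripheral if and only if its image is.
A Hausdorff limit of peripheral continua is peripheral, since the diameters of the disks tend to zero.
Thus $X^*$ and the set of windows are well defined and open.

If an arc is cut into two peripheral subarcs, it is peripheral.
So a crossing arc has arbitrarily short crossing subarcs.
It also has two disjoint crossing subarcs in its interior.
Indeed, let $t_0$ be the largest parameter for which the initial segment is peripheral.
Then the segment after $t_0$ crosses $J$. For $t_0<t<t'$ with $t'$ near $t_0$,
the segments before $t$ and after $t'$ both cross $J$, and they can be shortened slightly.

The following separation property is known \cite{BLM}, \cite{QYZ}. We include the short proof.

\begin{lemma}\label{lem:sep}
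There is a $\delta\in(0,1)$ such that distinct Fatou components satisfy
$\dist(\Omega,\Omega')\ge\delta\min(\diam\Omega,\diam\Omega')$.
\end{lemma}

\head{Proof.}
If not, there are $p_k\in\partial\Omega_k$, $p_k'\in\partial\Omega_k'$ and $b_k\to0$ such that
$|p_k-p_k'|=o(b_k)$ and $b_k=o(\min(\diam\Omega_k,\diam\Omega'_k))$.
Along a subsequence, $F_k(w)=f^{n_k}(p_k+b_kw)$ converges to a good representative $\phi$.
The components $f^{n_k}(\Omega_k)$ and $f^{n_k}(\Omega_k')$ have diameters bounded below,
and both come arbitrarily close to $\phi(0)$. So for large $k$ they equal one and the same component $\Omega$.
Join the images of $p_k$ and $p'_k$ by a small path in $\overline\Omega$, and pull it back by $F_k$.
We obtain a peripheral path from $p_k$ to $p_k'$, which is impossible.
\qed

\head{Deep segments.}
Put $\epsilon=\delta/10$. An affine map $\alpha$ is {\em deep} if $\alpha([-1,1])$ is not contained in the
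$\epsilon|\alpha'|$-neighborhood of any Fatou component.

\begin{lemma}\label{lem:deep}
A crossing arc has deep tangent maps $\tau_{t,r}$ with $r$ arbitrarily small.
\end{lemma}

\head{Proof.}
Parametrize by arclength. Pass to a crossing subarc $\gamma:I\to\C$, as short as we like, such that
$|\gamma(t+rs)-\tau_{t,r}(s)|\le\epsilon r$ for all $[t-r,t+r]\subset I$ and $|s|\le1$.

Suppose that for no dyadic subinterval $L=[t-r,t+r]$ of $I$ is $\tau_{t,r}$ deep.
Then each $\gamma(L)$ lies within $2\epsilon r$ of a Fatou component $\Omega_L$, and $\diam\Omega_L\ge r$.
If $L'$ is one half of $L$, then $\dist(\Omega_L,\Omega_{L'})\le3\epsilon r<\delta r/2$.
So $\Omega_L=\Omega_{L'}$ by Lemma \ref{lem:sep}.
Hence all the $\Omega_L$ coincide, and $\gamma(I)$ lies in the closure of this component, a contradiction.
\qed

Let $Q\subset X$ be the set of limits of sequences of deep maps $\alpha_k$ with $\alpha_k'\to0$.
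A deep segment meets $J$. So each such sequence has a convergent subsequence, and
$Q\subset\RF\cdot\{u_s:|s|\le1\}$. By a diagonal argument $Q$ is closed, hence compact.

\begin{lemma}\label{lem:Q}
Every point of $Q$ is a window.
\end{lemma}

\head{Proof.}
Let $F_k=f^{n_k}\circ\alpha_k$ converge to a good representative $\phi$, with $\alpha_k$ deep.
If $\phi([-1,1])$ is peripheral, then so is the arc $\alpha_kF_k^{-1}\phi([-1,1])$.
But $\alpha_k([-1,1])$ lies within $o(|\alpha_k'|)$ of this arc, contrary to depth.
\qed

\head{Proof of Theorem \ref{thm:W}.}
Let $Q'$ be a compact neighborhood of $Q$ consisting of windows.
For an interval $L\subset\R$, let $\alpha_L\in AU$ send $[-1,1]$ to $L$.

Let $x=[\phi]$ be a window, with $\phi$ good. Apply Lemma \ref{lem:deep} to two disjoint crossing subarcs
of $\phi|(-1,1)$. By (\ref{eq:blow}), we obtain disjoint intervals $L_1,L_2\subset(-1,1)$ such that
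$x\alpha_{L_1}$ and $x\alpha_{L_2}$ lie in the interior of $Q'$.
The same intervals work for all points near $x$. By compactness, there is a $\theta>0$ such that
for $x\in Q'$ we can choose $L_1$ and $L_2$ with lengths at least $2\theta$, and at least $2\theta$ apart.

For $x\in Q'$, repeat this choice inside each $L_i$, and so on.
We obtain a binary tree of intervals $L$ with $x\alpha_L\in Q'$, which defines a Cantor set $T_x$.
Each $L$ meets $K(x)$, so $T_x\subset K(x)$. Let
\[
Q_1=\{x'u_sa_t: x'\in Q',\ s\in K(x')\cap[-1,1],\ \log\theta\le t\le0\}.
\]
This is a compact subset of $\RF\cap X^*$. For $s\in T_x$ we have:
\begin{quote}
(i) $xu_sa_t\in Q_1$ for all $t\le0$; and

(ii) $T_x$ has a point $s'$ with $\theta^2r\le|s-s'|\le r$, for all $r\in(0,2]$.
\end{quote}
For (i), use an interval $L\ni s$ of the tree whose half-length $\ell$ satisfies $\theta\ell<e^t\le\ell$.
For (ii), use one with $\theta r/2<\ell\le r/2$, and take $s'$ in the child that does not contain $s$.

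Now let $W$ be the set of $y\in X$ for which there is a closed set $T\subset\R$, containing $0$,
such that the pair $(y,T)$ satisfies (i) for all $t\in\R$ and (ii) for all $r>0$, at every $s\in T$.
These conditions survive limits, rescaling, and translation by points of $T$.
So $W$ is a closed $A$-invariant subset of $Q_1$, and (1) holds.

For $x\in Q'$, assertion (2) follows by taking a limit of the sets $e^{-t_k}(T_x-s_k)$.
For a general window, first pass to $x\alpha_{L_1}$.
Finally, apply Lemma \ref{lem:deep} to a crossing subarc in the interior of $\gamma$.
It shows that $E(\gamma)$ meets $Q$, so (3) follows from (2).
\qed

\section{Mirrors and algebraic curves}\label{sec:alg}

In this section we study lines that belong to two different leaves.

For a meromorphic function $\phi$, write $\bar\phi(w)=\overline{\phi(\overline w)}$.
A germ $h$ at a real point is {\em real} if $\bar h=h$.
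We call $x=[\phi]$ {\em algebraic} if $P(\phi,\bar\phi)=0$ for a nonzero polynomial $P$.
Equivalently, $\phi(\R)$ lies in a real algebraic curve.
This condition depends only on the orbit $xAU$.

\begin{theorem}\label{thm:shared}
Let $\phi$ and $\chi$ be frames with $\phi=\chi\circ h$ near $0$, where $h$ is univalent, real and not affine.
Then $[\phi]$ and $[\chi]$ are algebraic.
\end{theorem}

\begin{theorem}\label{thm:limit}
If $x\in\RF$ is algebraic, then every limit of $xa_t$ as $t\to+\infty$ is a mirror.
\end{theorem}

Passing to the complex curve $(\phi,\bar\phi)$, and factoring $\phi$ through it, follows the approach of
Eremenko \cite{Eremenko} to invariant curves.
The comparison of maximal entropy measures along an algebraic curve is also a known device; see \cite{DFG}.

\head{Deck transformations.}
We first show that a deck transformation of a frame is never nearly affine on the scale of its displacement.

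\begin{lemma}\label{lem:deck}
Let $\phi$ be a frame and let $w_k\in K(\phi)$. Let $\kappa_k$ be germs at $w_k$ with $\phi\circ\kappa_k=\phi$
and $r_k=|\kappa_k(w_k)-w_k|>0$. Then the maps
\[
G_k(z)=\frac{\kappa_k(w_k+r_kz)-\kappa_k(w_k)}{r_k\,\kappa_k'(w_k)}
\]
cannot converge to the identity on a neighborhood of $0$.
\end{lemma}

\head{Proof.}
The frames $\phi(w_k+w)$ and $\phi(\kappa_k(w_k)+\kappa_k'(w_k)w)$ are tangent.
Their backward orbits agree at step $n$ only if $\phi^{(n)}(w_k)=\phi^{(n)}(\kappa_k(w_k))$.
By Lemma \ref{lem:base} this requires $r_k\ge\rho_0/|(\phi^{(n)})'(w_k)|$.
So the two frames are distinct, and Theorem \ref{thm:split} applies with $R_k\le r_k/\rho_0$.
The resulting transition map has germ
\[
H_k(z)=(r_k/R_k)\,G_k(R_kz/r_k).
\]
If $G_k\to\id$, then every Taylor coefficient of $H_k$ of order at least two tends to zero.
This is impossible, since the transition maps form a compact family with no affine member.
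\qed

\begin{prop}\label{prop:prime}
Suppose a frame factors as $\phi=p\circ g$, with $g$ entire and $p$ meromorphic on $\C$.
Then $g$ is affine or $p$ is rational.
\end{prop}

\head{Proof.}
Let $K=K(\phi)$. Suppose first that $g$ is a polynomial of degree $m\ge2$.
Near $\infty$ it has a deck transformation $\kappa(w)=e^{2\pi i/m}w+O(1)$.
Taking $w_k\to\infty$ in $K$, we contradict Lemma \ref{lem:deck}.

Now suppose $g$ and $p$ are both transcendental. By Wiman--Valiron theory \cite{Hayman},
there are $q_k\in\C$ and $\epsilon_k\ne0$ with $g(q_k)\to\infty$ and
\[
g(q_k+\epsilon_kz)/g(q_k)\to e^z\qquad\text{on }\C.
\]
By Picard's theorem $p^{-1}(J)$ is unbounded, and $g(K)$ contains all but at most one of its points.
Also $g(K)$ is connected, by Lemma \ref{lem:K}.
So for large $k$ there is a $\zeta_k\in g(K)$ with $|\zeta_k|=|g(q_k)|$.
By Hurwitz's theorem, $\zeta_k=g(w_k)$ for a point $w_k=q_k+O(\epsilon_k)$, and $w_k\in K$.
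Then $g(w_k+\epsilon_kz)/\zeta_k\to e^z$.
So $g$ has deck transformations which, in the coordinate $z$, converge to $z+2\pi i$ near $0$.
This again contradicts Lemma \ref{lem:deck}.
\qed

\head{Proof of Theorem \ref{thm:shared}.}
Since $h$ is real, $(\phi,\bar\phi)=(\chi,\bar\chi)\circ h$. So these two maps $\C\to\chat\times\chat$
parametrize the same germ of a complex curve.
Let $S$ be the Riemann surface obtained by maximal continuation of this germ, branch points included
(its analytic configuration \cite{Weyl}). Both maps factor through $S$.
If $S$ is compact, its two coordinate functions are algebraically dependent, and we are done.

Otherwise the universal cover of $S$ is $\C$, because $S$ receives a nonconstant map from $\C$.
Lifting, we obtain entire functions $g,\tilde g$ and meromorphic functions $p,q$ on $\C$ with
\[
(\phi,\bar\phi)=(p,q)\circ g,\qquad(\chi,\bar\chi)=(p,q)\circ\tilde g,\qquad g=\tilde g\circ h.
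\]
As $h$ is not affine, one of $g$ and $\tilde g$ is not affine; say $g$.
Apply Proposition \ref{prop:prime} to $\phi=p\circ g$ and to $\phi=\bar q\circ\bar g$.
It shows that $p$ and $q$ are rational, so they are algebraically dependent.
\qed

\head{Proof of Theorem \ref{thm:limit}.}
Let $\mu$ be the measure of maximal entropy of $f$. It is a probability measure with support $J$ and
continuous local potentials, and $f^*\mu=d\cdot\mu$ \cite{Sibony}.
For a measure $\nu$, let $\bar\nu$ be its image under complex conjugation.

Let $x=[\phi]$. Write $(\phi,\bar\phi)=(p,q)\circ g$, where $(p,q):S\to\chat\times\chat$ is the normalization
of the irreducible algebraic curve containing the image.
That curve is invariant under $(z,z')\mapsto(\overline{z'},\overline z)$, so $\deg p=\deg q$.
Hence $p^*\mu-q^*\bar\mu$ has total mass zero, and it equals $dd^cu$ for a continuous function $u$ on the
compact surface $S$. Therefore
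\[
\phi^*\mu-\overline{\phi^*\mu}=dd^c(u\circ g),\qquad\text{with $u\circ g$ bounded.}
\]
Suppose $\Psi_k(w)=\phi^{(n_k)}(R_kw)$ converges to a frame $\Psi$, with $R_k\to\infty$. Then $n_k\to\infty$, and
\[
\Psi_k^*\mu-\overline{\Psi_k^*\mu}=d^{-n_k}\,dd^c\big(u(g(R_kw))\big)\to0.
\]
Since the potentials of $\mu$ are continuous, $\Psi_k^*\mu\to\Psi^*\mu$.
So $\Psi^*\mu$ is invariant under conjugation, and so is its support $K(\Psi)$.
\qed

\head{Local structure of mirrors.}
We will need two more facts. If $[\phi]\in\RF$ is a mirror, let $\sigma_\phi$ be the reflection
$\phi(w)\mapsto\phi(\overline w)$, defined near $\phi(0)$. It preserves $J$.

\begin{lemma}\label{lem:mirror}
Let $[\phi]\in\RF$ be a mirror.
\begin{enumerate}
\item If $\phi_k\to\phi$ and the $[\phi_k]$ are mirrors, then the germ $\phi_k^{-1}\circ\phi$ at $0$ is real for all large $k$.
\item $[\phi]$ is a window.
\end{enumerate}
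\end{lemma}

\head{Proof.}
For (1), apply Lemma \ref{lem:levin} to $\sigma_\phi\circ\sigma_{\phi_k}$. It gives $\sigma_{\phi_k}=\sigma_\phi$.

For (2), take $\phi$ good, and suppose $\phi([-1,1])\subset\overline\Omega$ for a Fatou component $\Omega$.
Then $z=\phi(0)$ lies on $\partial\Omega$.
Points of the Jordan domain $\Omega$ near $z$ can be joined by small paths in $\Omega$.
So $\sigma_\phi$ sends them into a single Fatou component with $z$ on its boundary, and this must be $\Omega$.
Thus, near $z$, $\sigma_\phi$ preserves $\overline\Omega$ and its exterior.
Take a point of the exterior near $z$, and join it to its reflection by a small path in the exterior.
This path meets the axis $\phi([-1,1])$, a contradiction.
\qed

\section{Sweeping by parallel lines}\label{sec:sweep}

From now on, an {\em invariant set} is a closed $AU$-invariant subset of $X$.
This section gives the criterion we use to show that such a set is all of $X$.

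\begin{theorem}\label{thm:sweep}
Let $E$ be an invariant set and let $y\in X^*$. Suppose $yv_s\in E$ for all $s>0$, or for all $s<0$.
Then $E=X$.
\end{theorem}

The Kleinian model is \cite[Cor.\ 4.2]{MMO1}.
The last step of the proof rules out an invariant field of directions on $J$; compare \cite{EvS}.

\head{Proof.}
Since $X^*$ is open, the horizontal lines near $\R$ meet $K(y)$.
So there is a $b\in K(y)$ with $yn_w\in E$ for all $w$ near $b$.
Any limit $x_0\in\RF$ of $yn_ba_t$, $t\to-\infty$, then satisfies $x_0N\subset E$.

For $\zeta\in S^1$ let $m_\zeta(w)=\zeta w$, and for $x\in X$ put
\[
\Theta(x)=\{\zeta\in S^1:xm_\zeta N\subset E\}.
\]
This closed set is unchanged when $x$ is moved by $AN$, and $\Theta(xm_\xi)=\xi^{-1}\Theta(x)$.
If $x_k\to x$, then $\limsup\Theta(x_k)\subset\Theta(x)$.
The orbits of $\Aff$ are dense, so for any $x$ and $x'$ the set $\Theta(x')$ contains a rotated copy of $\Theta(x)$.
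A closed subset of $S^1$ cannot properly contain a rotated copy of itself.
Hence all the sets $\Theta(x)$ are rotations of one another. They are nonempty, since $1\in\Theta(x_0)$.

Tangent frames have the same $\Theta$. Indeed, by (\ref{eq:blow}) their orbits under $a_t$, $t\to-\infty$,
have a common limit point $x_\infty$. Each of the two sets is contained in $\Theta(x_\infty)$ and is a rotation of it,
so both equal $\Theta(x_\infty)$.

Now take $(\Psi,\tilde\Psi)\in\cP$, with transition map $H$, and let $\Theta$ be the common value for this pair.
For $b\in K(\Psi)$ near $0$, the frames $\Psi(b+w)$ and $\tilde\Psi(H(b)+H'(b)w)$ are tangent.
So $\Theta$ is invariant under rotation by $\arg H'(b)$.
If the rotation group of $\Theta$ were finite, we would have $\Im H'=0$ on $K(\Psi)$ near $0$.
Since $H'$ is not constant, an open subset of $J$ would then lie in an arc, which is false.
Thus $\Theta=S^1$. Hence $\Theta(x)=S^1$ for all $x$, and $E=X$.
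\qed

\section{Lines far from the mirrors}\label{sec:far}

In this section we prove:

\begin{theorem}\label{thm:far}
Let $E$ be an invariant set that meets $W$. Then either $E=X$, or $E\cap W$ contains a mirror.
\end{theorem}

\head{Returns of a horocycle.}
We begin by comparing a horocycle with its own returns to $W$.

\begin{lemma}\label{lem:return}
Let $y\in W$. There exist $y'\in W\cap\overline{yU}$, points $y_k\in yU$, numbers $R_k\to\infty$,
representatives $\chi_k$ of $y'$ and $\tilde\chi_k$ of $y_k$, and univalent maps $h_k$ on $D(\rho R_k)$, such that:
\begin{enumerate}
\item $\chi_k=\tilde\chi_k\circ h_k$ and $h_k(0)\to0$;
\item $\chi_k(R_kz)\to\Psi(z)$ and $h_k(R_kz)/R_k\to H(z)$, where $H$ is the transition map of a pair $(\Psi,\tilde\Psi)\in\cP$.
\end{enumerate}
If $y$ is a mirror, then $h_k$ is real for large $k$, and $y$ is algebraic.
\end{lemma}

\head{Proof.}
Choose $S_k\in T(y)$ with $|S_k|\to\infty$, such that $y_k=yu_{S_k}$ converges to a point $y'\in W$.
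Choose representatives $\phi_k\to\phi$. There are affine maps $\beta_k\to\id$ such that
$\phi_k\circ\beta_k$ is tangent to $\phi$.

We claim that $\phi_k\circ\beta_k\ne\phi$ for all large $k$.
If equality holds for $j$ and $k$, then $y$ is fixed by $u_{S_k}\beta_k\beta_j^{-1}u_{-S_j}$.
For $k\gg j\gg0$ this map is not the identity, and its derivative is close to $1$.
That contradicts Proposition \ref{prop:X}.

Apply Theorem \ref{thm:split} to $\phi$ and $\phi_k\circ\beta_k$, obtaining $n_k$, $R_k\to\infty$ and $H_k$. Put
\[
\chi_k=\phi^{(n_k)},\qquad\tilde\chi_k=\phi_k^{(n_k)},\qquad h_k(w)=\beta_k(R_kH_k(w/R_k)).
\]
Then (1) holds, and (2) holds along a subsequence because $\cP$ is compact.

If $y$ is a mirror, so are $y_k$ and $y'$. Near $0$ we have $h_k=\phi_k^{-1}\circ\phi$, which is real by
Lemma \ref{lem:mirror}. It is not affine, so $y_k$ is algebraic by Theorem \ref{thm:shared}, and hence so is $y$.
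\qed

\head{Minimal sets.}
As in \cite{Margulis} and \cite{MMO2}, a closed $U$-invariant set $Y$ is {\em minimal} if it meets $W$
and $\overline{yU}=Y$ for every $y\in Y\cap W$.
Since $W$ is compact, Zorn's lemma provides a minimal set inside any closed $U$-invariant set that meets $W$.

\begin{lemma}\label{lem:drift}
Let $Y$ be minimal and apply Lemma \ref{lem:return} to a point $y\in Y\cap W$.
Suppose $s_k\in T(y')$ satisfies $|s_k|\le\rho R_k/2$, and
\[
h_k'(s_k)\to e^t,\qquad\Im h_k(s_k)\to p,\qquad t,p\in\R.
\]
Then $Ya_{-t}v_{-p}\subset Y$.
\end{lemma}

\head{Proof.}
Passing to a subsequence, $y'u_{s_k}$ converges to a point $y_\infty=[\phi_\infty]$ of $Y\cap W$.
By the Koebe theorem $\chi_k'(s_k)=O(1/R_k)$. So the convergence is realized by {\em forward} iterates:
\[
f^{m_k}\circ\chi_k(s_k+w)\to\phi_\infty(w),\qquad m_k\ge0.
\]
By Lemma \ref{lem:return}(2), $h_k(s_k+w)-h_k(s_k)\to e^tw$ on $\C$.
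Since $\chi_k=\tilde\chi_k\circ h_k$, it follows that
\[
f^{m_k}\circ\tilde\chi_k(h_k(s_k)+w)\to\phi_\infty(e^{-t}w).
\]
Thus the points $y_ku_{\Re h_k(s_k)}\in Y$ converge to $y_\infty a_{-t}v_{-p}$.
The element $a_{-t}v_{-p}$ normalizes $U$, and $\overline{y_\infty U}=Y$. The lemma follows.
\qed

\head{Proof of Theorem \ref{thm:far}.}
Let $Y\subset E$ be a minimal set, and apply Lemma \ref{lem:return} to $y\in Y\cap W$.
The point $[\Psi]=\lim y'a_{\log R_k}$ belongs to $E\cap W$. There are two cases.

\head{(i) $H$ is real.}
Then $[\Psi]$ is algebraic by Theorem \ref{thm:shared}.
By Theorem \ref{thm:limit}, any limit of $[\Psi]a_t$ as $t\to+\infty$ is a mirror in $E\cap W$.

\head{(ii) $H$ is not real.}
Then $P=(H-\bar H)/2i$ has a zero of some finite order $m$ at the origin.
Define $P_k$ in the same way from $h_k(R_kz)/R_k$, so $P_k\to P$. For real $s$,
\[
p_k(s):=\Im h_k(s)=R_kP_k(s/R_k).
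\]
By Hurwitz's theorem there is a fixed disk about $0$ on which, for large $k$, $P_k$ is the product of a
polynomial of degree $m$ and a function whose modulus lies in $[1/C,C]$. Here $C$ is independent of $k$.

We have $p_k(0)\to0$, while $\max_{|s|\le\eta R_k}|p_k(s)|\to\infty$ for each small $\eta>0$.
So there are $r_k>0$, with $r_k=o(R_k)$, such that $\max_{|s|\le r_k}|p_k(s)|=1$.
Apply Theorem \ref{thm:W}(1) at the scales $(\theta^2/2)^jr_k$, $0\le j\le m$.
It gives $m+1$ points of $T(y')\cap[-r_k,r_k]$ whose mutual distances are at least a fixed multiple of $r_k$.
By Lagrange interpolation, one of these points $s_k$ satisfies
\[
c\le|p_k(s_k)|\le1,
\]
with $c>0$ independent of $k$. Also $h_k'(s_k)\to H'(0)=1$.
Along a subsequence $p_k(s_k)\to p\ne0$, and Lemma \ref{lem:drift} gives $Yv_{-p}\subset Y$.

Hence $E$ contains $yv_{-jp}a_t=ya_tv_{-jpe^{-t}}$ for all integers $j\ge0$ and all $t\in\R$.
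Let $y''\in W$ be a limit of $ya_t$ as $t\to+\infty$.
Then $y''v_{-sp}\in E$ for all $s>0$. Since $W\subset X^*$, Theorem \ref{thm:sweep} gives $E=X$.
\qed

\section{Lines near a mirror}\label{sec:near}

In this section we show that a curve which approaches a mirror must either touch it along an
uncountable set or have a dense orbit. We then deduce the results of the introduction.

\begin{theorem}\label{thm:near}
Let $[\phi]\in\RF$ be a mirror, with $\phi$ good, and let $E\neq X$ be an invariant set.
Let $c_k:[-2,2]\to\C$ be arcs converging to $\phi|[-2,2]$ in the $C^1$ topology.
Suppose $E$ contains every limit point in $X$ of tangent maps
\[
w\mapsto c_k(\sigma_k)+\epsilon_kc_k'(\sigma_k)w,\qquad|\sigma_k|\le3/2,\quad 0<\epsilon_k\to0.
\]
Then $c_k$ meets $\phi([-1,1])$ in an uncountable set for all large $k$.
\end{theorem}

\head{Lines parallel to a mirror.}
On a mirror, the nonlinearity of the transition maps produces invariance under $A$.

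\begin{prop}\label{prop:parallel}
Let $y\in W$ be a mirror and let $p\ne0$. Any invariant set $E$ containing $yv_p$ equals $X$.
\end{prop}

\head{Proof.}
Let $Y\subset\overline{yU}$ be a minimal set. It consists of mirrors, and $Yv_p\subset E$.
Apply Lemma \ref{lem:return} to a point of $Y\cap W$. The maps $h_k$ and $H$ are real.
Since $H$ is not affine, $H'(\sigma)\ne1$ for all small $\sigma\ne0$.

Given a small $\eta>0$, choose $s_k\in T(y')$ with $\theta^2\eta\le|s_k|/R_k\le\eta$.
Along a subsequence $s_k/R_k\to\sigma\ne0$, and $h_k'(s_k)\to H'(\sigma)=e^t$ with $t\ne0$.
By Lemma \ref{lem:drift}, $Ya_{-t}\subset Y$. Since $Ya_{-t}$ meets $W$, minimality gives $Ya_{-t}=Y$.
As $\eta\to0$ we have $t\to0$. The stabilizer of $Y$ in $A$ is closed, so $YA=Y$.

Therefore $Yv_{pe^t}=Ya_tv_pa_{-t}\subset E$ for all $t$, and Theorem \ref{thm:sweep} applies.
\qed

\head{Proof of Theorem \ref{thm:near}.}
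By Lemma \ref{lem:mirror}, $x=[\phi]$ is a window. Let $T_x$ be the Cantor set of Theorem \ref{thm:W}.
The arcs $\phi^{-1}\circ c_k$ converge to the identity in $C^1$.
So over $[-1,1]$ they are the graphs of functions $p_k\to0$.

Suppose the conclusion fails along a subsequence. Then we can choose $s_k\in T_x$ with
$\epsilon_k=|p_k(s_k)|>0$. Let $\tau_k$ be the tangent map of $c_k$, with scale $\epsilon_k$, at the point
$\phi(s_k+ip_k(s_k))$. Then
\[
\tau_k(w)=\phi\big(s_k+\epsilon_k(\pm i+w+o(1))\big).
\]
Pass to a subsequence on which the sign is constant and $xu_{s_k}a_{\log\epsilon_k}$ converges.
The limit $y$ is a mirror in $W$, and $\tau_k\to yv_{\pm1}$.
So $yv_{\pm1}\in E$, and $E=X$ by Proposition \ref{prop:parallel}. This is a contradiction.
\qed

\head{The exceptional curve.}
Let $\Sigma$ be the real Zariski closure of the union of the curves $\phi(\R)$,
over all representatives $\phi$ of mirrors in $W$. This union is forward invariant, so $f(\Sigma)\subset\Sigma$.

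Each $\phi(\R)$ lies in a real algebraic curve, by Lemma \ref{lem:return}.
Since $W$ is $A$-invariant, we need only use frames with $|\phi'(0)|=1$, and these form a compact set.
By Lemma \ref{lem:mirror}(1), the Zariski closure of $\phi(\R)$ is locally constant on this set.
So only finitely many curves occur, and $\Sigma$ is a real algebraic curve (or is empty).

\begin{prop}\label{prop:arc}
If $\gamma$ crosses $J$ and $E(\gamma)\ne X$, then $f^n(\gamma)\cap\Sigma$ is uncountable for some $n$.
\end{prop}

\head{Proof.}
By Theorems \ref{thm:W}(3) and \ref{thm:far}, $E(\gamma)\cap W$ contains a mirror $[\phi]$, with $\phi$ good.
Write $\phi=\lim f^{n_k}\circ\tau_{t_k,r_k}$, and put $c_k(s)=f^{n_k}(\gamma(t_k+r_ks))$.
Then $c_k\to\phi$ in $C^1$ on $[-2,2]$.
The tangent map of $c_k$ at $\sigma_k$, with scale $\epsilon_k\to0$, has the form
\[
w\mapsto f^{n_k}\circ\tau_{t_k+r_k\sigma_k,\,r_k\epsilon_k}(w+o(1)).
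\]
So all limits of such maps lie in $E(\gamma)$.
By Theorem \ref{thm:near}, $f^{n_k}(\gamma)$ meets $\phi(\R)\subset\Sigma$ in an uncountable set for large $k$.
\qed

\head{Proof of Theorem \ref{thm:C1}.}
We may replace $\gamma$ by a crossing subarc in $\C$.
By Proposition \ref{prop:arc}, we may assume $E(\gamma)=X$.
Then for every frame $\phi$ with $\phi'(0)\ne0$, the vector $(\phi(0),\phi'(0))$ is a limit of vectors tangent to
the curves $f^n(\gamma)$. By Picard's theorem, these vectors are dense in the tangent bundle of $\chat$.
\qed

\head{Proof of Theorem \ref{thm:main}.}
If the orbit is not dense, then some $f^n(\gamma)$ meets $\Sigma$ in an uncountable set.
By analyticity $f^n(\gamma)\subset\Sigma$.
The whole orbit then lies in the real algebraic curve $f^{-n}(\Sigma)$.
\qed

\head{Proof of Theorem \ref{thm:planes}.}
Let $E=\overline{xAU}$, and suppose $E\ne X$. Moving $x$ along its orbit, we may assume it is a window in $\RF$.
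Let $\chi$ be a good representative and put $\gamma=\chi|[-1,1]$. By (\ref{eq:blow}), $E(\gamma)\subset E$.
So by Proposition \ref{prop:arc} and analyticity, $f^n(\chi(\R))\subset\Sigma$ for some $n$.
Thus $x$ is algebraic.

By Theorem \ref{thm:limit}, there are $t_k\to+\infty$ such that $xa_{t_k}$ converges to a mirror in $\RF$.
Choose representatives $\phi_k\to\phi$, with $\phi$ good, and put $c_k=\phi_k|[-2,2]$.
The limits of tangent maps of the $c_k$ are limits of points of $xAU$, again by (\ref{eq:blow}).
By Theorem \ref{thm:near}, for large $k$ the map $\phi^{-1}\circ\phi_k:D(5)\to\C$ takes real values at
uncountably many real points. So it is real.
Since $K(\phi)$ is symmetric, so is $K(\phi_k)\cap D(5)$.
Hence $K(x)\cap D(5e^{t_k})$ is symmetric for all large $k$, and $x$ is a mirror.
\qed

\head{Proof of Theorem \ref{thm:generic}.}
Suppose $\Sigma\ne\emptyset$, and let $[\chi]\in W$ be a mirror.
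Choose $\epsilon_k\to0^+$ and $n_k\to\infty$ such that $\phi_k(w)=f^{n_k}(\chi(\epsilon_kw))$ converges to a good frame.
By Lemma \ref{lem:mirror}, for $k\gg j\gg0$ the map $h=\phi_k^{-1}\circ\phi_j$ is real and close to the identity on $D(2)$.
So $w\mapsto h(\epsilon_kw/\epsilon_j)$ is a real univalent map sending $D(1)$ into a compact subset of itself.
It has an attracting fixed point with real multiplier.
This map is conjugate by $\phi_k$ to a branch of the inverse of $f^{n_k-n_j}$, which proves the first assertion.

The multiplier of a repelling fixed point of $f^n$ is locally a holomorphic function on $\Rat_d$.
It cannot be a constant $\lambda_0$. Indeed, the condition that $f^n$ has a fixed point of multiplier $\lambda_0$
is Zariski closed in $\Rat_d$. It fails for $z^d+c$ with $c$ large, since all nonzero multipliers of this map tend to infinity with $c$.
So each of these countably many local functions is real only on a set of measure zero.
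The second assertion now follows from Theorem \ref{thm:C1}.
\qed

\end{document}
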